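\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,amsthm,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Lifting metrics from singular orbit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and Main Results}

Let a Lie group $G$ act properly on a smooth manifold $M$, with connected orbit space $X=M/G$. An invariant Riemannian metric on $M$ makes $X$ a length space. The distance is determined by the Riemannian metric induced on the principal stratum $X_0$, which is open and dense. K.~Grove asked for a description of the metrics on $X$ that arise in this way.

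Mendes \cite{Men1,Men2} answered this question when $X$ is an orbifold, using the fact that the slice representations are then polar. Here we make no assumption on the singularities of $X$.

Put $C^\infty(X)=C^\infty(M)^G$, and fix one quotient metric $g_0$. We call a Riemannian metric $g$ on $X_0$ a \emph{smooth metric on $X$} if:
\begin{enumerate}
\item[(i)] for every $f\in C^\infty(X)$, the function $|\nabla f|_g^2$ extends to an element of $C^\infty(X)$;
\item[(ii)] every point of $X$ has a neighbourhood on which $C^{-1}g_0\le g\le Cg_0$ for some constant $C$.
\end{enumerate}
Quotient metrics clearly satisfy both conditions. Our main result is the converse.

\begin{theorem}\label{main}
Assume that the identity component of the principal isotropy group is abelian. Then every smooth metric on $X$ is induced by a smooth $G$-invariant Riemannian metric on $M$.
\end{theorem}

The hypothesis holds as soon as one isotropy group is finite or abelian. It can also always be arranged without changing $X$. If $H$ is a principal isotropy group, the \emph{core} of $M$ is the closure of the set of points with isotropy $H$. It is a submanifold on which $N(H)/H$ acts with trivial principal isotropy and with orbit space $X$; see \cite{GS,Bil}. This leads to a description of all quotient metrics on an arbitrary orbit space.

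\begin{corollary}\label{core}
For any proper action, the following conditions on a Riemannian metric $g$ on $X_0$ are equivalent:
\begin{enumerate}
\item $g$ is a smooth metric on $X$;
\item $g$ is induced by a smooth invariant metric on the core of $M$;
\item some diffeomorphism from $X$ onto the orbit space of some proper action takes $g$ to a quotient metric.
\end{enumerate}
\end{corollary}

Theorem \ref{main} follows from a lifting theorem for symmetric tensors of every order. Near a \emph{boundary point}, that is, a point in a stratum of codimension one, $X$ is a half-space with smooth coordinates $u\ge0$ and $t=(t_1,\dots,t_{d-1})$. Here $u=r^2$, with $r$ the radial coordinate in the non-trivial part of the slice. A symmetric contravariant $k$-tensor $\sigma$ on $X_0$ is \emph{admissible} if:
\begin{enumerate}
\item[(a)] $\sigma(df_1,\dots,df_k)$ extends to an element of $C^\infty(X)$ for all $f_i\in C^\infty(X)$;
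\item[(b)] near each boundary point, the coefficient of $\partial_u^j\partial_t^I$ in $\sigma$ is divisible by $u^{\lceil j/2\rceil}$.
\end{enumerate}
Given (a), condition (b) says that $|\sigma|_{g_0}$ is bounded near boundary points. Nothing further is required at the deeper strata.

\begin{theorem}\label{tensors}
Under the hypothesis of Theorem \ref{main}, a symmetric contravariant tensor on $X_0$ is induced by a smooth $G$-invariant symmetric tensor on $M$ if and only if it is admissible.
\end{theorem}

The essential ingredient is algebraic. Let $V$ be an orthogonal representation of a compact Lie group $K$. Call $(x,p)\in V\oplus V$ \emph{horizontal} if the orbit $Kx$ is principal and $p$ is normal to it at $x$. Let $\cS=\cS(V,K)$ be the algebra of restrictions of complex-valued $K$-invariant polynomials on $V\oplus V$ to the set of horizontal pairs. It is the coordinate ring of the main component of the symplectic reduction of $T^*V$ at level zero.

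\begin{theorem}[Normality Theorem]\label{normal}
If the principal isotropy group of $V$ has abelian identity component, then $\cS(V,K)$ is integrally closed.
\end{theorem}

Here is an outline of the proofs. The normalization of $\cS$ turns out to be the algebra of admissible polynomial tensors. So Theorem \ref{normal} lifts Taylor series, and a theorem of Malgrange then produces smooth lifts. To prove Theorem \ref{normal} we pass to differential operators. The invariant operators on $V$, modulo those which annihilate invariant functions, are the invariant sections of a mixed Hodge module on $V_\C\times V_\C$. The hypothesis on the principal isotropy gives an inequality between weights and roots, and this inequality forces the Hodge filtration to be the order filtration. Strictness of the Hodge filtration then gives the vanishing of local cohomology that we need. The argument fails for one family of representations, which we call \emph{critical}. These are reduced to smaller groups by classical invariant theory.

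For $k=1$, Theorem \ref{tensors} is Schwarz's lifting theorem for vector fields \cite{Sch80}, which holds for all actions and which we do not use. Normality of $\cS$ was known in two opposite situations. For polar representations it is the two-variable Chevalley theorem of Joseph \cite{Jos} and Tevelev \cite{Tev}; see also \cite{Men2,BLLT}. For $2$-large representations, where the zero fibre of the moment map is a normal complete intersection, see \cite{Sch95,HSS,FL}. Theorem \ref{normal} contains Joseph's theorem and the $2$-large orthogonal case. It also covers non-polar representations for which that zero fibre is reducible.

Several ideas come from elsewhere. The reduction to slices follows \cite{Men1}. Hodge filtrations were applied to the commuting variety by Ginzburg \cite{Gin}. The estimate for local cohomology is Teleman's \cite{Tel}, and the inequality between weights and roots is that of Benoist and Kobayashi \cite{BK}.

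One case is left open: for non-abelian principal isotropy we obtain a lift to the core, but not in general to $M$ itself. Our proofs would give such a lift whenever $\cS$ is normal for all slice representations, and it is natural to ask whether this always holds.

Section \ref{geometry} derives Theorems \ref{main} and \ref{tensors} and Corollary \ref{core} from the Normality Theorem. Section \ref{algebra} proves the Normality Theorem. After some general remarks, it treats the non-critical and the critical representations in turn; see Theorems \ref{noncritical} and \ref{critical}.

\section{Lifting metrics and symmetric tensors}\label{geometry}

We begin with the polynomial version of admissibility. Let $W=V_\C$, and put
$$A=\C[W]^K,\qquad R=\C[W\oplus W]^K.$$
The algebra $\cS$ is a quotient of $R$. It is a Poisson algebra of functions on the cotangent bundle of the principal stratum of $V/K$. The invariants
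$$q=|x|^2,\qquad e=\langle x,p\rangle,\qquad q^*=|p|^2$$
generate a Hamiltonian action of $SL_2$. The part $\cS_k$ of degree $k$ in $p$ consists of the symmetric $k$-derivations of $A$ induced by invariant polynomial tensors on $V$.

Each stratum of codimension one in $V/K$ defines a prime ideal $\fp\subset A$ of height one. Let $\cT_k$ be the set of symmetric $k$-derivations $F$ of $A$ such that, for every such $\fp$, the element $F(f_1,\dots,f_k)$ lies in the symbolic power $\fp^{(\lceil j/2\rceil)}$ whenever $j$ of the $f_i$ lie in $\fp$. Put $\cT=\bigoplus_k\cT_k$.

By Luna's slice theorem \cite{Lun}, near any point of $\Spec A$ the algebra $\cS$ agrees \'etale locally with the corresponding algebra for the slice representation. Indeed, an invariant tensor on a tube acts on invariant functions only through its component along the slice. The slice representations at closed $K_\C$-orbits are the complexifications of those of $V$; see \cite[Proposition 5.8]{Sch80}.

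\begin{proposition}\label{hull}
For every orthogonal representation, $\cT$ is the normalization of $\cS$.
\end{proposition}

\begin{proof}
Over the principal stratum both algebras consist of all symmetric derivations. At a stratum of codimension one, the slice is the sum of a trivial representation and a representation of cohomogeneity one. There $\cS$ is generated by the $t_i$, the $\partial_{t_i}$, and
$$q=u,\qquad e=2u\,\partial_u,\qquad q^*=4u\,\partial_u^2 .$$
This algebra is normal, is flat over $A$, and equals $\cT$. Hence $\cT$ is the intersection of the localizations of $\cS$ at the height one primes of $A$, and so it is integrally closed.

Let $N$ be the normalization of $\Spec\cS$. It remains to show that no prime divisor $E\subset N$ maps into a subset of codimension two of $\Spec A$, because then the elements of $\cT$ have no poles on $N$. Suppose that $E$ is such a divisor. After passing to a slice and splitting off the trivial summand, we may assume that $\dim V/K\ge2$ and that $E$ maps to $0$. The action of $SL_2$ and the Hamiltonian vector fields lift to $N$; see \cite{Sei}.

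Suppose first that $E$ is not stable under the flow $(x,p)\mapsto(x+sp,p)$. Then a general orbit of this flow meets $E$. So there is a linearly independent real horizontal pair $(x,p)$ such that all homogeneous invariants of positive degree vanish at some point $w=x+sp$, $s\in\C$. The real and imaginary parts of $w$ satisfy $\operatorname{Im}w\perp\mathfrak k\cdot\operatorname{Re}w$. Thus $w$ is a non-zero minimal vector, and its $K_\C$-orbit is closed by \cite{KN}. This contradicts the vanishing of the invariants.

So $E$ is stable under this flow. It is also stable under $(x,p)\mapsto(x,p+sx)$, which fixes $A$, and hence under $SL_2$. Therefore $q$, $e$ and $q^*$ all vanish on $E$. Near a general point of $E$, their Hamiltonian fields are, along $E$, multiples of the Hamiltonian field of a local equation of $E$. The $SL_2$-orbits in the affine variety $E$ thus have dimension at most one, so they are points. Then $SL_2$ acts trivially on the tangent space of $N$ at a general point of $E$, and hence on $N$. This is absurd.
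\end{proof}

Next comes the linear case of Theorem \ref{tensors}.

\begin{proposition}\label{linear}
Assume that the principal isotropy group of $V$ has abelian identity component. Then every admissible $k$-tensor $\sigma$ on $V/K$ is induced by a smooth $K$-invariant symmetric tensor $\tau$ on $V$. If $\sigma$ is dual to a smooth metric, then $\tau$ is positive definite at $0$.
\end{proposition}

\begin{proof}
Let $y_1,\dots,y_m$ be real homogeneous generators of $A$. The functions $\sigma_I=\sigma(dy_{i_1},\dots,dy_{i_k})$ are smooth and invariant on $V$. We must solve the linear system
\begin{equation}\label{system}
\tau(dy_{i_1},\dots,dy_{i_k})=\sigma_I\qquad\text{for all } I .
\end{equation}

Let $\sigma_I^{(a)}$ be the term of degree $a-k+\sum_l\deg y_{i_l}$ in the Taylor series of $\sigma_I$ at $0$. Every homogeneous relation among the $y_i$ gives, by the chain rule, homogeneous linear relations among the $\sigma_I$. These pass to the Taylor terms. So for each $a$ the $\sigma^{(a)}_I$ define a symmetric $k$-derivation $\sigma^{(a)}$ of $A$.

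Let $f_1,\dots,f_k\in A$ be homogeneous, with $j$ of them in $\fp$. By (b), $\sigma(df_1,\dots,df_k)$ vanishes to order $j$ along the preimage in $V$ of the corresponding stratum. This preimage is invariant under dilations, so each Taylor term also vanishes to order $j$ along it. Since $u=r^2$, this means that $\sigma^{(a)}\in\cT_k$.

By Theorem \ref{normal} and Proposition \ref{hull} we have $\cT_k=\cS_k$. So $\sigma^{(a)}$ is induced by an invariant tensor with homogeneous coefficients of degree $a$, and is zero if $a<0$. Borel's theorem and averaging now give a smooth invariant tensor which solves \eqref{system} to infinite order at $0$.

The same argument applies to the slice representation at any $x\in V$, which has the same principal isotropy group. Extend the resulting tensor from the slice to a tube around $Kx$. The $y_i$ are smooth functions of generators for the invariants of the slice \cite{Sch75}, so the extension solves \eqref{system} to infinite order at $x$.

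A linear system with real analytic coefficients and smooth right-hand side has a smooth solution if it has a formal solution at every point \cite[Chapter VI]{Mal}. Averaging such a solution over $K$ gives $\tau$.

Finally, suppose that $\sigma$ is dual to a smooth metric. If $Kp$ is principal, then $(sp,p)$ is horizontal for $s>0$. By (ii), $\tau_{sp}(p,p)\ge c|p|^2$ for small $s$, with $c>0$ independent of $p$. Letting $s\to0$ and using density, we get $\tau_0(p,p)\ge c|p|^2$ for all $p$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{tensors} and \ref{main}]
A tensor induced from $M$ satisfies (a) and is locally bounded, so it is admissible.

Conversely, cover $M$ by tubes $G\times_KV$. Proposition \ref{linear} lifts an admissible tensor to $V$. The lift extends to a $G$-invariant tensor on the tube which is tangent to the fibres of $G\times_KV\to G/K$. Passing to the quotient is linear over $C^\infty(X)$ for contravariant tensors. So an invariant partition of unity glues the local lifts.

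If $g$ is a smooth metric on $X$, its dual is admissible, by (i) and (ii). On a smaller tube the lift is positive definite along the fibres. A $K$-invariant complement of $\mathfrak k$ in $\mathfrak g$ defines an invariant distribution which is complementary to the fibres and tangent to the orbits. Add to the lift any invariant positive definite tensor along this distribution. This does not change the induced tensor, and makes the lift positive definite. Glue as before and take the dual.
\end{proof}

\begin{proof}[Proof of Corollary \ref{core}]
With the restricted metric, the core has quotient metric $g_0$. Its slice representations are the actions of $N_K(H)/H$ on $V^H$. By the Luna--Richardson theorem \cite{LR} and \cite{Sch75}, the core therefore defines the same algebra $C^\infty(X)$. Theorem \ref{main} now shows that (1) implies (2), and (2) clearly implies (3).

Assume (3). Diffeomorphisms of orbit spaces preserve the strata \cite{Bie}, and hence preserve admissibility. So the dual $g^{-1}$ is admissible, which gives (i). By Theorem \ref{tensors} it lifts to the core of $M$, so that locally $g^{-1}\le Cg_0^{-1}$. Exchanging the two actions gives the opposite inequality.
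\end{proof}

\section{The Normality Theorem for orthogonal representations}\label{algebra}

\subsection{General Remarks}
From now on $G$ denotes $K_\C$, and every representation is assumed to have a principal isotropy group with abelian identity component. This property passes to slices and to the identity component of $K$.

We prove Theorem \ref{normal} by induction on $\dim K$. Since $\cS(V,K)=\cS(V,K^0)^{K/K^0}$, we may assume that $K$ is connected. A trivial summand only adds polynomial variables, so we may assume that $V^K=0$ and $V\neq0$. We may also assume that the kernel of the action is finite. All slices away from the origin then have groups of smaller dimension. By the induction hypothesis and Proposition \ref{hull},
\begin{equation}\label{punctured}
\cS=\cT\quad\text{over }\Spec A\setminus\{0\}.
\end{equation}

Fix a maximal torus. For $\lambda$ in the real span of its cocharacters, put
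$$\Delta(\lambda)=\sum_\beta|\beta(\lambda)|-\sum_\alpha|\alpha(\lambda)| .$$
Here $\beta$ runs over the weights of $W$, with multiplicity, and $\alpha$ runs over all roots. Both families are symmetric under negation. Write $W^\lambda$ for the kernel of $\lambda$ on $W$. The following inequality is that of \cite{BK}. We include a short proof, whose method is used again below.

\begin{lemma}\label{tempered}
$\Delta(\lambda)\ge0$ for all $\lambda$.
\end{lemma}

\begin{proof}
Use induction on $\dim K$, with the reductions above. (The identity component of the kernel is a central torus, and does not affect $\Delta$.) If $W^\lambda\ne0$, then $\lambda$ annihilates a non-zero $v\in V$. As a $K_v$-module, $V$ is the sum of $\mathfrak k/\mathfrak k_v$ and the slice. So $\Delta(\lambda)$ has the same value for $V$ and for the slice, and induction applies.

Otherwise $\lambda$ lies in an open chamber $\cC$ of the arrangement of hyperplanes $\beta=0$. Its closure is a pointed cone, on which $\Delta$ is homogeneous and concave. So it is enough to consider its extremal rays. If the rank is at least two, these lie on the hyperplanes, and have been treated already. In rank one, $K$ is a circle or is locally $SU(2)$. In the latter case, at the coroot, $\sum|\beta|\ge4=\sum|\alpha|$ for every non-trivial real representation.
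\end{proof}

We call $V\neq0$ \emph{critical} if there is a $\lambda$ with $\Delta(\lambda)=0$ and $W^\lambda=0$. The simplest example is $Sp(1)$ acting on $\HH$.

\subsection{Non-critical Representations}
In this subsection $V$ is not critical. Grade $R$ by \emph{weight}, meaning degree in $x$ minus degree in $p$. Let $I\subset R$ be the ideal generated by the elements of positive weight. Call a complex of graded $R$-modules \emph{negative} if all its local cohomology modules $H^i_I$ live in negative weights. This property is preserved by shifts, cones and direct summands.

\begin{lemma}\label{levi}
Let $\lambda$ be a cocharacter with $\Delta(\lambda)=0$, and let $L\subset G$ be its centralizer. Let $U$ be an $L$-module whose weights for the maximal torus are sums of distinct roots of $L$. Then $(\C[W^\lambda\oplus W^\lambda]\otimes U)^L$ is negative.
\end{lemma}

\begin{proof}
In this proof $\beta$ runs over the weights of $W^\lambda$ and $\alpha$ over the roots of $L$. Let $\Delta_\lambda$ be the function formed from these. For any $\eta$ and small $\epsilon>0$,
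$$\Delta(\lambda+\epsilon\eta)=\epsilon\,(\Delta_\lambda(\eta)+\ell(\eta))$$
with $\ell$ linear. Lemma \ref{tempered}, applied with $\pm\eta$, gives $\Delta_\lambda\ge|\ell|$. We claim that
\begin{equation}\label{strict}
\sum|\beta(\eta)-1|=\sum\max(1,|\beta(\eta)|)>\sum|\alpha(\eta)|\qquad\text{for all }\eta.
\end{equation}
The equality holds by symmetry. If the inequality failed, then $\Delta_\lambda(\eta)=\ell(\eta)=0$ and no $\beta(\eta)$ would vanish. Then $\lambda+\epsilon\eta$ would show that $V$ is critical.

Put $Y=W^\lambda\oplus W^\lambda$, and let $\C^*$ act on it by $(sx,s^{-1}p)$. The map $R\to\C[Y]^L$ is finite \cite{Lun2}. So the zero set of $I$ in $Y$ is the zero set of the $L$-invariants of positive weight. This is the unstable locus of $L\times\C^*$ for a character of $\C^*$, and it has a Kempf--Ness stratification.

Each stratum belongs to a rational cocharacter $\nu=(\eta,-1)$. It has the form $L\times_QY'$, where $Y'$ is open in the sum of the non-negative $\nu$-eigenspaces of $Y$, and $Q$ is the parabolic subgroup of $\eta$. Its normal bundle $\mathcal N$ has negative $\nu$-weights, with sum
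$$-\sum|\beta(\eta)-1|+\tfrac12\sum|\alpha(\eta)| .$$

We now argue as in \cite[\S2]{Tel}. Local cohomology along the stratum is filtered with quotients $\det\mathcal N\otimes\Sym^j\mathcal N\otimes U$. Functions on $Y'$, and the cohomology of the nilradical of $Q$, contribute only non-positive $\nu$-weights. The module $U$ contributes at most $\frac12\sum|\alpha(\eta)|$. By \eqref{strict}, all $\nu$-weights that occur are negative. On $L$-invariants the $\nu$-weight is the weight, and the lemma follows.
\end{proof}

Let $D$ be the algebra of polynomial differential operators on $W$, and let $\bar D$ be the image of $D^G$ in $\operatorname{End}A$. Let $F_k\bar D$ be the image of the operators of order at most $k$. Taking symbols gives surjections of Poisson algebras
$$R\longrightarrow\gr\bar D\longrightarrow\cS .$$

\begin{proposition}\label{hodge}
The $R$-module $\gr\bar D$ is negative.
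\end{proposition}

The proof uses the following facts about mixed Hodge modules, which we regard as filtered right $D$-modules \cite{Sai1,Sai2}.
\begin{itemize}
\item They form an abelian category in which objects have finite length and morphisms are strict for the Hodge filtration. The localization map $\cM\to\cM[1/f]$ is a morphism.
\item Under a projective map, the direct image of the filtered $D$-module is strict, and gives the Hodge filtration on the cohomology modules. For a pure module, the direct image is the sum of its shifted cohomology modules in the filtered derived category, and these are semisimple.
\item The direct image of the constant module from the complement of a simple normal crossing divisor is computed by the logarithmic de Rham complex. The graded pieces of its weight filtration are sums of Tate twists of the constant modules of the closed strata.
\end{itemize}

\begin{proof}
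\emph{Step 1: a compactification.} Choose a smooth projective toroidal $G\times G$-equivariant compactification $\bar G$ of $G$, whose fan refines the hyperplanes $\beta=0$. See \cite[\S6.2]{BrK} for its existence and for the local structure used here. The boundary $\partial$ is a simple normal crossing divisor, and its closed strata are the orbit closures.

The graphs $\{(gx,x)\}$, for $g\in G$, extend to a subbundle $\cE$ of the trivial bundle $W\oplus W$ on $\bar G$. Indeed, by the local structure it suffices to check this on the closure of the torus, where it holds because each $\beta$ has constant sign on each cone.

Let $O$ be an orbit, $\lambda$ a cocharacter in the relative interior of its cone, and $z=\lim_{s\to0}\lambda(s)\in O$. Let $L$ be the centralizer of $\lambda$, and let $Z\subset L$ be the central torus spanned by the cone. The stabilizer of $z$ has Levi factor $\operatorname{diag}(L)\cdot(Z\times1)$. The cocharacter $\nu=(\lambda,-\lambda)$ is central in this Levi factor. Its weights are as follows:
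\begin{itemize}
\item negative on the nilradical of the stabilizer;
\item positive on the normal space of $O$;
\item on $T_zO$, the numbers $|\alpha(\lambda)|$ for the roots $\alpha$ outside $L$, together with zero on $\mathfrak l/\mathfrak z$;
\item the numbers $|\beta(\lambda)|$ on each of $\cE_z^*$ and $(W\oplus W)/\cE_z$.
\end{itemize}
The last item holds because $\cE_z=(W^{<0}\oplus0)+\operatorname{diag}(W^\lambda)+(0\oplus W^{>0})$.

\emph{Step 2: invariant cohomology.} For an equivariant sheaf $\cF$ on $\bar G$ put
$$\cF'=\cF\otimes\det\cE^*\otimes\Sym\cE^*\otimes\Sym\big((W\oplus W)/\cE\big).$$
This is a module over the functions on $T^*(W\times W)$, and we let $R$ act through the first factor. Grade it by the scaling action on $W\times W$, shifted so that $\det\cE^*$ has weight zero. We claim:
\begin{enumerate}
\item[(A)] For $\cF=\Omega^j_{\bar G}(\log\partial)$, restriction is an isomorphism
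$$R\Gamma(\bar G,\cF')^{G\times G}\to R\Gamma(G,\cF')^{G\times G}.$$
\item[(B)] For $\cF=\Omega^j_B$, with $B$ an orbit closure, $R\Gamma(B,\cF')^{G\times G}$ is negative.
\end{enumerate}

To see this, filter by local cohomology along the orbits $O$. Let $\mathcal N$ be the normal space of $O$ at $z$, in $\bar G$ or in $B$ respectively. The invariant part of the contribution of $O$ is built from the cohomology of the stabilizer of $z$, with coefficients in the modules
$$\cF'_z\otimes\det\mathcal N\otimes\Sym^i\mathcal N .$$
The cohomology of the nilradical can only raise $\nu$-weights, and only the part of $\nu$-weight zero contributes.

In case (A), the weights on $\cF_z$ are at least $-\sum|\alpha(\lambda)|$, and $\det\cE_z^*$ has weight $\sum|\beta(\lambda)|$. If $O\ne G$, then $\det\mathcal N$ has positive weight. So all weights exceed $\Delta(\lambda)\ge0$, and the boundary orbits contribute nothing.

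In case (B), the weights on $\cF_z\otimes\det\mathcal N$ are at least $-\sum|\alpha(\lambda)|$. So all weights are at least $\Delta(\lambda)$. Weight zero occurs only if $\Delta(\lambda)=0$ and $i=0$. As a module for $\operatorname{diag}(L)$, the part of weight zero is then either zero or of the form
$$\Lambda^l(\mathfrak l/\mathfrak z)^*\otimes\C[W^\lambda\oplus W^\lambda].$$
No character of $L$ intervenes, because the weights and the roots are symmetric. The torus $Z\times1$ acts on this part by scalars. So the contribution of $O$ is negative, by Lemma \ref{levi}.

\emph{Step 3: Hodge modules.} Let $P$ be the total space of $\cE$, and let $a:P\to W\times W$ be the projection, which is projective. The open set $P|_G$ is $G\times W$. Take the direct image to $P$ of its constant Hodge module, apply $a_*$, and let $\cM$ be the cohomology module in degree zero. For an orbit closure $B$, let $\cM_B^i$ be the cohomology modules of the direct image under $a$ of the constant module on $P|_B$.

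All these $D$-modules are equivariant under the connected group $G\times G\times\C^*$, whose action is determined by the $D$-module structure. So their subquotients are equivariant as well, and morphisms respect the action. Write $\Gamma$ for the exact functor of $G\times G$-invariant global sections.

The direct images are computed by the complexes
$$\Omega^\bullet_P(\log)\otimes a^*D_{W\times W}\qquad\text{and}\qquad\Omega^\bullet_{P|_B}\otimes a^*D_{W\times W}.$$
Pass to the associated graded complexes, and filter by the degree of forms along the base. Along the fibres one obtains the Koszul complex of the inclusion $\cE\subset W\oplus W$, which is exact except at the top. Hence the graded direct images are built from the cohomology of the sheaves $\cF'$ in (A) and (B), respectively.

By (B), the invariant part of the graded direct image from $P|_B$ is negative. This direct image splits as the sum of its cohomology modules. So the equivariant spectral sequence for its local cohomology degenerates, and each $\Gamma(\gr\cM_B^i)$ is negative.

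By the weight filtration and semisimplicity, every composition factor of $\cM$ is a Tate twist of a direct summand of some $\cM^i_B$. A Tate twist only shifts the Hodge filtration. By strictness we conclude that $\Gamma(\gr\cM')$ is negative for \emph{every} subquotient $\cM'$ of $\cM$.

\emph{Step 4: identification of $\bar D$.} By (A), the filtered space $\Gamma(\cM)$ is the top cohomology of the invariant part of $\Omega^\bullet_{G\times W}\otimes a^*D_{W\times W}$. Up to a shift, its filtration is induced by the order of operators.

Take the cokernel in the $W$-direction first. Over $1\in G$ this gives the $D$-module of the diagonal, which is $D$ with its order filtration. Invariant sections over $G$ are therefore the elements of $D^G$. The differential in the $G$-direction is the action of $\mathfrak g$. Thus
$$\Gamma(\cM)=D^G/(D\mathfrak g)^G,$$
with the quotient of the order filtration and with its usual weights.

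Choose a non-zero $f\in A$ vanishing on the non-principal strata. Over the principal stratum the moment map equations define the conormal bundle of the orbits. So, after inverting $f$, the graded algebra of $D^G/(D\mathfrak g)^G$ injects into $\cS[1/f]$. The kernel of $\Gamma(\cM)\to\bar D$ is therefore the $f$-torsion. Let $\cM'$ be the image of $\cM\to\cM[1/f]$. Then $\Gamma(\gr\cM')=\gr\bar D$, and Step 3 applies.
\end{proof}

\begin{theorem}\label{noncritical}
If $V$ is not critical and \eqref{punctured} holds, then $\cS=\cT$.
\end{theorem}

\begin{proof}
Let $J$ be the kernel of $\gr\bar D\to\cS$, and let $C=\cT/\cS$. We first show that both are killed by a power of $q$. For $C$ this is \eqref{punctured}.

Let $Q\in\bar D$ have order exactly $k$ as a differential operator on $A$. We claim that its symbol lies in $\cT_k$. Near a boundary point, the slice theorem and averaging show that $Q$ acts like an $O(m+1)$-invariant operator on $\R^{m+1}\times\R^{d-1}$. So it is a combination, with smooth coefficients in $(u,t)$, of the operators
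$$(u\partial_u)^\epsilon\big(4u\partial_u^2+2(m+1)\partial_u\big)^l\partial_t^I,\qquad\epsilon\in\{0,1\}.$$
The symbols of these are independent and satisfy (b), which proves the claim.

By \eqref{punctured}, some $q^nQ$ has the same symbol as an element of $F_k\bar D$. Subtracting this element and using induction on $k$, we find that $q^{n'}Q\in F_k\bar D$ for some $n'$. Hence every element of $J$ is killed by a power of $q$.

Now $J$ and $C$ are finitely generated Poisson $R$-modules. So the radicals of their annihilators are Poisson ideals. These ideals contain $q$, hence $e$, which is a multiple of $\{q,q^*\}$. Bracketing with $e$ measures weight, so they contain $I$. Thus $J$ and $C$ are $I$-torsion.

It follows that $H^1_I(\cS)=H^1_I(\gr\bar D)$. Since $\cT$ is a domain, $C$ embeds in $H^1_I(\cS)$. By Proposition \ref{hodge}, $C$ lives in negative weights. But $C$ is a rational $SL_2$-module, so its weights are symmetric. Hence $C=0$.
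\end{proof}

\subsection{Critical Representations}
Now let $V$ be critical. After passing to a finite cover, $K$ is a product of simple factors and a torus. We show that one or two of the simple factors act in a standard way.

Let $\cC$ be the chamber of the arrangement $\beta=0$ which contains a $\lambda$ as in the definition. On $\cC$ the function $\Delta$ is concave and non-negative, and it vanishes at an interior point. So it vanishes identically. In particular no root vanishes on $\cC$. Take $\lambda$ generic in $\cC$, and use it to define positive weights and positive roots. Then
\begin{equation}\label{rho}
\sum_{\beta>0}\beta=2\rho,
\end{equation}
where $2\rho$ is the sum of the positive roots.

For a positive root $\alpha$, decompose $W$ into $\alpha$-strings. A string is \emph{cut} if it contains weights of both signs. A string of length $l$ with $i$ positive weights contributes $i(l-i)$ to the pairing of \eqref{rho} with $\alpha^\vee$. Strings come in pairs, exchanged by negation. Indeed, a string equal to its own negative has even length, as there is no zero weight. It is therefore symplectic, and occurs with even multiplicity.

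For simple $\alpha$, two consecutive weights of opposite signs in an $\alpha$-string form a \emph{crossing with label $\alpha$}. We record three consequences of \eqref{rho}.

\smallskip
(C1) \emph{Each simple root labels exactly two crossings. They are negatives of each other, and lie in strings of length two.} This follows from $\langle2\rho,\alpha^\vee\rangle=2$.

\smallskip
(C2) \emph{If $w_0$ is the longest element of the Weyl group, then $\beta$ and $w_0\beta$ have opposite signs.} Indeed, the weights that are positive on $w_0\lambda$ have sum $-2\rho$. Adding this to \eqref{rho}, we see that the weights positive on both $\lambda$ and $w_0\lambda$ have sum zero. So there are none.

\smallskip
(C3) \emph{Consider a simple factor with highest root $\theta$ and dual Coxeter number $h$, and let $j$ be the Dynkin index of $W$ for this factor. Then $j-(2h-2)$ is even and non-negative. If $j=2h$, then all $\theta$-strings have length at most two, and $\gamma+\theta$ is a weight for some positive weight $\gamma$.} Indeed, $\langle2\rho,\theta^\vee\rangle=2h-2$, while a string of length $l$ contributes $(l^3-l)/6$ to $j$. This exceeds $i(l-i)$ by $0$ for a cut string of length two, by $1$ for an uncut one, and by at least $2$ for a longer string.

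\begin{lemma}\label{small}
Some simple factor has $j=2h-2$.
\end{lemma}

\begin{proof}
The adjoint representation has index $2h$. So if the lemma fails, then by (C3) the quadratic form
$$\Phi(\lambda)=\sum\beta(\lambda)^2-\sum\alpha(\lambda)^2$$
is non-negative. We show by induction on $\dim K$ that a representation with $\Phi\ge0$ has two properties. It is not critical, and whenever $\Delta(\lambda)=0$, the non-zero numbers $\beta(\lambda)$ and $\alpha(\lambda)$ agree, with multiplicities.

As in Lemma \ref{tempered}, passing to slices proves the second property when $W^\lambda\ne0$. So it remains to exclude that $V$ is critical. In rank one the only critical representation is $\HH$, for which $\Phi$ is negative definite.

In higher rank, the second property holds on the boundary of $\cC$. So $\Phi$ vanishes there, and hence identically. Thus $K$ is semisimple and $j=2h$ for each factor. For each factor choose $\gamma$ as in (C3). At a boundary point of $\cC$, the largest value of a root is taken by the highest root $\theta$ of some factor. No weight has a larger value, so the corresponding $\gamma$ vanishes at that point.

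Hence $\cC$ has no more facets than $K$ has factors. It follows that all factors are $SU(2)$, each with four strings of length two. An irreducible summand then involves at most two factors, since a product of three is symplectic and would occur twice. So every weight has the form $\pm\theta/2$ or $\pm\theta/2\pm\theta'/2$. For the factor with the largest $\theta(\lambda)$, the weight $\gamma+\theta$ is larger than all of these, which is a contradiction.
\end{proof}

Write $G=G_1\times G_2$ with $G_1$ simple. Let $U$ be a non-trivial self-dual irreducible $G_1$-module occurring in $W$, and let $E$ be its multiplicity space. Let $b$ be the least positive value of $\lambda$ on $U$. Call a weight $u$ of $E$ \emph{central} if $|u(\lambda)|<b$. Let $n(u)$ be the number of weights $\beta$ of $U$ with $\beta+u>0$.

A step $u\to u-\alpha$ in a string of $E$, with $\alpha$ simple, produces $n(u)-n(u-\alpha)$ crossings with label $\alpha$. By (C1) this number is at most two. If it is two, then the step is $u\to-u$, and it forms a string which occurs only once in $E$. In that case $E$ and $U$ are symplectic. Follow a chain of steps from the highest to the lowest weight of an irreducible summand of $E$. Using (C2), we obtain:

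\smallskip
(C4) \emph{Each irreducible summand of $E$ contains either a central weight, or weights $\pm u$ with $n(\pm u)=\frac12\dim U\pm1$. The second case occurs only for symplectic $U$.}

\smallskip
(C5) \emph{If $U$ is orthogonal, then it has no zero weight and occurs only once in $W$.} Indeed, let $u$ be central. A zero weight of $U$ would lie in a string of length at least three for some simple root, and the translate of this string by $u$ would be cut. So $U$ has no zero weight. The crossings in $U+u$ come in pairs with equal labels. By (C1), $E$ therefore has only one central weight, counted with multiplicity. So $E$ is irreducible and this weight is $0$. If $E$ were non-trivial, a string of $E$ through $0$ would again give a cut string of length at least three.

\begin{proposition}\label{structure}
If $V$ is critical, then one of the following holds.
\begin{enumerate}
\item A factor $SU(n)$ of $K$, with $n\ge3$, acts on $V$ as $\C^n\otimes\C^{n-1}$ plus a trivial representation.
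\item A product of factors $K'=Sp(n)\times Sp(m)$ acts on $V$ as
$$V'=\operatorname{Hom}_\HH(\HH^m,\HH^n)\oplus\HH^n$$
plus a trivial representation. Here $m=n-1\ge0$ or $m=n\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G_1$ be a factor as in Lemma \ref{small}. By the tables in \cite{AVE}, the non-trivial irreducible modules which can occur in an orthogonal module of index less than $2h$ are the following, up to duality:
$$\begin{array}{l|l|l}
G_1&2h-2&\text{modules (with index)}\\\hline
SL_n&2n-2&\C^n\ (1),\quad\Lambda^2\C^n\ (n-2)\\
Sp_{2n}&2n&\C^{2n}\ (1),\quad\Lambda^2_0\C^{2n}\ (2n-2)\\
Spin_n,\ n\ge7&2n-6&\C^n\ (2),\ \text{(half-)spin for }n=7,\dots,12\ (2,2,4,4,8,8)\\
\mathsf G_2,\mathsf F_4,\mathsf E_6,\mathsf E_7&6,16,22,34&\C^7\ (2),\ \C^{26}\ (6),\ \C^{27}\ (6),\ \C^{56}\ (12)
\end{array}$$
Modules which are not orthogonal occur in dual pairs. By (C5), the condition $j=2h-2$ then leaves only the cases below.

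\emph{$SL_n$ on $n-1$ copies of $\C^n$ and their duals.} This is (1) for $n\ge3$, and (2) for $n=2$.

\emph{$SL_n$, $n\ge5$, on $\Lambda^2\C^n\oplus\C^n$ and its dual.} Here $\Lambda^2\C^n$ occurs once, and gives a weight fixed by $w_0$. This contradicts (C2).

\emph{$SL_4$ on $\Lambda^2\C^4$, two copies of $\C^4$, and their duals.} The summand $\Lambda^2\C^4$ contains both crossings for one of the two outer simple roots. To supply the other two labels, the copies of $\C^4$ must have $2$ and $3$, or $1$ and $2$, positive weights. But (C2) requires four in total.

\emph{$Spin_{11}$ or $Spin_{12}$ on two copies of a $32$-dimensional module $U$, together with $\C^{12}$ in the second case.} Let $\pm u$ be the weights of $E$, and let $\pm\gamma$ be the weights of $U$ with values $\pm b$. No weight of $U$ is half a root. So the steps of $U$ at which $\lambda$ changes sign come in distinct opposite pairs.

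If $u$ is central, such a pair gives four crossings with the same label. If not, then $n(\pm u)=16\pm1$ by (C4), and the same happens for any such pair which avoids $\pm\gamma$. So every chain of steps from the highest to the lowest weight of $U$ must meet $\pm\gamma$.

The weights of $U$ correspond to the subsets of $\{1,\dots,5\}$, and the level of a weight is the sum of the subset. A weight of level at most $4$ is larger than more than $16$ others. So $\pm\gamma$ lie in levels $5$ to $10$. These levels are crossed by the three disjoint chains
\begin{gather*}
5,\ 51,\ 52,\ 53,\ 54,\ 541;\qquad 41,\ 42,\ 43,\ 431,\ 432,\ 4321;\\
32,\ 321,\ 421,\ 521,\ 531,\ 532.
\end{gather*}
One of them avoids $\pm\gamma$ and extends to a full chain, which is a contradiction.

\emph{$Sp_{2n}$, $n\ge2$, on $2n$ copies of $U=\C^{2n}$.} Each weight $u$ of $E$ gives at most one crossing with a label from $G_1$. By (C1), the values $n(u)$ are therefore
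$$1,\dots,n-1,\ n,\ n,\ n+1,\dots,2n-1 .$$
Let $E_1\subset E$ be the irreducible summand containing the value $2n-1$. By (C2) it contains the value $1$, so it is self-dual and symplectic. Each step in $E_1$ either lowers $n(u)$ by one or has the form $u\to-u$. Hence $E_1$ contains all values other than $n$.

A full chain in a symplectic irreducible module has an odd number of steps. So a step $u\to-u$ does occur, and half a root is a weight of $E_1$. By (C1), all strings of $E_1$ have length at most two, so its weights form one Weyl orbit. Thus $E_1$ is the standard module of a factor $G_1'=Sp_{2m}$, with $m=n$ or $m=n-1$. The summand $U\otimes E_1$ contains all crossings with labels from $G_1'$, except those for the long simple root when $m=n$. If $m=n-1$, the rest of $E$ has dimension two and central weights, and $G_1'$ acts trivially on it.

Suppose that $m\ge2$. Let $U'$ be a non-trivial irreducible $G_1'$-module occurring in the part of $W$ fixed by $G_1$. There is one if $m=n$, since the long label must occur. Orthogonal irreducible $Sp_{2m}$-modules have a zero weight, so $U'$ is symplectic by (C5).

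Apply (C4) to $U'$. It gives a weight $u$ such that the set $\Pi$ of weights $\beta$ of $U'$ with $\beta+u>0$ consists of all positive weights and at most one more, of value $-b$. Both $u$ and $-u$ produce crossings. Hence $m=n$, and $u$ produces exactly one crossing, with the long label. So the sum of $\Pi$ is $\epsilon_1+\dots+\epsilon_m$, where $\pm\epsilon_i$ are the weights of $\C^{2m}$.

But the $\epsilon_i$ belong to $\Pi$. If $U'\ne\C^{2m}$, then $\Pi$ also contains the highest weight of $U'$, whose value exceeds $b$, and the sum is too large. So $U'=\C^{2m}$ and $u$ is central. No step leads from a central weight to a weight producing no crossing. So $U'$ occurs exactly twice in the part of $W$ fixed by $G_1$. This gives (2), after exchanging the two factors if $m=n$.

There remains the case $n=2$, $m=1$. If $G_1'$ acts trivially on the part of $W$ fixed by $G_1$, we again have (2). Otherwise, delete the factor $Sp(2)$ from $K$. Replace the summand $\HH^2\oplus\HH^2$ of $V$ by the copy of $\HH$ in which the Hermitian product of the two vectors takes its values. Up to trivial summands this is the quotient of $V$ by $Sp(2)$, which acts freely at a general point. So the principal isotropy group is unchanged.

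The new summand has weights $\pm\epsilon_1\pm u$, with $u$ central. Its positive weights have sum $2\epsilon_1$, so \eqref{rho} still holds, and the new representation is critical. By induction on $\dim K$ it has factors as in (1) or (2). Such factors could act on the new summand only if they were a single $Sp(1)$ acting nowhere else. But $G_1'$ does act elsewhere, and the strings of any other $Sp(1)$ in the new summand are uncut, so it too acts elsewhere by (C1). Hence these factors act trivially on the new summand, and they are as in (1) or (2) for $V$ as well.
\end{proof}

\begin{theorem}\label{critical}
If $V$ is critical, then $\cS(V,K)\cong\cS(V'',K'')$ for a representation with $\dim K''<\dim K$ whose principal isotropy group has abelian identity component.
\end{theorem}

\begin{proof}
Let $K_2$ be the product of the remaining factors of $K$, and let $V_2$ be the trivial summand in Proposition \ref{structure}.

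In case (1), put
$$V''=(\C^{n-1}\otimes\C^{n-1})\oplus V_2\subset V,\qquad K''=U(n-1)\times K_2 .$$
Every horizontal pair at a general point of $V$ is conjugate to a pair in $V''$. A general pair in $V''$ is horizontal for $K$ if and only if it is horizontal for $K''$. So restriction embeds $\cS(V,K)$ in $\cS(V'',K'')$.

The $U(n-1)$-invariants of vectors in $\C^{n-1}$ are generated by Hermitian products, and these extend to $\C^n$. Restriction is $K_2$-equivariant, so it is also onto on $K_2$-invariants. Both $SU(n)$ and $U(n-1)$ act freely at a general point, with the same quotient. So the principal isotropy groups agree.

In case (2), $K_2$ acts on $V'$ only by right multiplication of $\HH^n$ by unit quaternions. Let $V'_\R\subset V'$ consist of the real matrices and real vectors. Put
$$V''=V'_\R\oplus V_2,\qquad K''=O(n)\times O(m)\times K_2,$$
with $K_2$ acting trivially on $V'_\R$.

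By the singular value decomposition, a general $K'$-orbit in $V'$ is determined by the singular values of the matrix and the absolute values of the corresponding coordinates of the vector. So it meets $V'_\R$ and is preserved by $K_2$. Both $V'/K'$ and $V'_\R/(O(n)\times O(m))$ have dimension $n+m$. Hence the two normal spaces agree at general real points. As before, restriction embeds $\cS(V,K)$ in $\cS(V'',K'')$.

The $O(n)\times O(m)$-invariants of two matrices $B_1,B_2$ and two vectors $v_1,v_2$ are generated by the functions $\operatorname{tr}w$ and $v_i^twv_j$, where $w$ is a word in the matrices $B_kB_l^t$; see \cite{Pro}. These extend to the quaternionic functions $\operatorname{Re}\operatorname{tr}w$ and $\operatorname{Re}(v_i^*wv_j)$, which are $K$-invariant. So restriction is onto. Finally, since $K_2$ preserves the $K'$-orbits in $V'$, the principal isotropy group of $K$ maps onto that of $K_2$ on $V_2$. The latter has the same identity component as that of $K''$.
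\end{proof}

Theorem \ref{noncritical} in the non-critical case, and Theorem \ref{critical} in the critical case, complete the induction and prove Theorem \ref{normal}.

\end{document}
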